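\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Fpcl}{\overline{\mathbb{F}}_{p}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Oss}{\Omega^{\mathrm{ss}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\CS}{CS}
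\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\renewcommand{\subset}{\subseteq}

\title{Character Sheaves and the Fundamental Groups of Affine Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be a smooth affine curve over an algebraically closed field $k$ of characteristic $p>0$. We study how much of $U$ is remembered by its \'etale fundamental group. Using Artin--Schreier characters of inertia groups, we first prove the local Grothendieck conjecture in characteristic $p$ for all perfect residue fields. We then move these characters in algebraic families in order to recover global differential forms. Finally, we prove that every outer isomorphism between the fundamental groups of two such curves comes from a unique isomorphism of schemes. In particular, the profinite group $\pi_1(U)$ determines both $U$ and $k$. This answers a question of Harbater and Tamagawa.
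\end{abstract}

\section{Introduction}
Let $K$ be a complete discrete valuation field whose residue field $k$ is algebraically closed. The units of $K$ are the points of a pro-algebraic group $L^+\G_m$ over $k$, and Serre's class field theory \cite{Ser61} identifies its fundamental group with $\gal_K^{\mathrm{ab}}$. Deshpande and Wagh \cite{DW} extended this to an arbitrary torus $T$ over $K$. They constructed an isomorphism
\begin{equation}\label{eq:DW}
\CS(L^+T)\cong H^1_{\ell\text{-adic}}(\gal_K,\check T(\ql)),
\end{equation}
functorial in $T$, between character sheaves on $L^+T$ and inertial Langlands parameters. The right hand side is defined by group theory. The left hand side consists of geometric objects over $k$, which have a depth and which can vary in families.

In this paper we reconstruct geometry from Galois groups. We work in characteristic $p>0$ and consider the Artin--Schreier characters of all the finite separable extensions $E/K$ at once; these correspond to the character sheaves of order $p$ on the induced tori $\res_{E/K}\G_m$. It turns out that their depths, together with the functoriality in $E$, already determine the field $K$. This leads to our first result, in which $K^s$ denotes a separable closure of $K$.

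\begin{theorem}\label{thm:main1}
Let $K$ and $K'$ be complete discrete valuation fields of characteristic $p$ with perfect residue fields. Let $\alpha:\gal_K\to\gal_{K'}$ be an isomorphism of profinite groups which matches the upper numbering ramification groups $\gal_K^u$ and $\gal_{K'}^u$ for all $u\geq 0$. Then there is a unique field isomorphism $\phi:K^s\to K'^s$ such that
\begin{equation}\label{eq:equiv}
\phi(\gamma x)=\alpha(\gamma)\phi(x)\quad\text{for all }\gamma\in\gal_K,\ x\in K^s.
\end{equation}
\end{theorem}

For finite residue fields this is the local analogue of Grothendieck's anabelian conjecture, proved by Abrashkin \cite{Abr00,Abr10}. The case of algebraically closed residue fields is the one that occurs in the following global problem.

Let $U$ be a smooth connected affine curve over an algebraically closed field $k$. In characteristic $0$ the group $\pi_1(U)$ is a free profinite group, and it remembers only the Euler characteristic of $U$. In characteristic $p$ it is far larger. Harbater \cite{Har94} asked whether it then determines $U$ and $k$, and Tamagawa \cite{Tam99,Tam02} developed this question into an anabelian conjecture over algebraically closed fields. In contrast with Grothendieck's original conjecture, no Galois action of a ground field is part of the data.

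Suppose that $U'$ is a second such curve, over a field $k'$, and that $\alpha:\pi_1(U)\to\pi_1(U')$ is an isomorphism. Tamagawa proved that $\alpha$ preserves inertia subgroups. We will see that Theorem \ref{thm:main1}, in a slightly stronger form, applies to any one of them. It gives an identification $k=k'$. Moreover, if $Y$ is the compactification of a finite \'etale cover of $U$ and $Y'$ corresponds to $Y$ under $\alpha$, it gives an isomorphism $\phi:K_y\to K_{y'}$ of the local fields at a pair of points at infinity. Our second result shows that this formal isomorphism respects global objects. Let $\Oss(Y)\subset H^0(Y,\Omega^1_Y)$ be the largest subspace on which the Cartier operator is bijective.

\begin{theorem}\label{thm:main2}
In the situation above, the isomorphism $\phi:K_y\to K_{y'}$ carries the expansions at $y$ of the forms in $\Oss(Y)$ onto the expansions at $y'$ of the forms in $\Oss(Y')$.
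\end{theorem}

Here is the idea of the proof. By Theorem \ref{thm:main1}, $\alpha$ respects algebraic families of character sheaves at $y$. In such a family, the parameters at which some Hasse--Witt invariant drops can be read off from the fundamental group. We show that these parameters generate essentially the same fields as the torsion points of the Jacobian. The criterion of N\'eron--Ogg--Shafarevich then allows us to detect bad reduction, and bad reduction detects the forms in $\Oss(Y)$.

Since ratios of such forms generate the function field of the universal cover, we are able to deduce our principal result.

\begin{theorem}\label{thm:main3}
Let $U$ and $U'$ be smooth connected affine curves over algebraically closed fields $k$ and $k'$ of positive characteristic. Then the natural map
\[
\Isom_{\mathrm{schemes}}(U,U')\longrightarrow \Isom(\pi_1(U),\pi_1(U'))/\Inn(\pi_1(U'))
\]
is bijective.
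\end{theorem}

Thus $\pi_1(U)$ determines the scheme $U$ and the field $k$, and $\Out(\pi_1(U))$ is the automorphism group of the scheme $U$. For example, the affine lines over $\Fpcl$ and over $\overline{\F_p(s)}$ have non-isomorphic fundamental groups.\\

\noindent{\textit{\bf Related works.}} The analogue of Theorem \ref{thm:main1} for finite extensions of $\mathbb{Q}_p$ is due to Mochizuki \cite{Moc97}. Abrashkin's theorem assumes that the residue fields are finite. Differential forms attached to Artin--Schreier theory also play a role in his approach \cite{Abr10}. Our argument rests on a rigidity statement for additive maps, Lemma \ref{lem:growth}. This is reminiscent of Fontaine's theorem on Galois equivariant endomorphisms of $\mathbb{C}_p$ \cite{Fon03}, and its proof uses trace estimates in the manner of Tate \cite{Tat67}.

To our knowledge, the following are the strongest earlier results towards Theorem \ref{thm:main3}. Tamagawa \cite{Tam99} recovered the genus, the number of punctures and the inertia subgroups from $\pi_1(U)$. He also proved that $\pi_1(U)$ determines the isomorphism class of $U$ among curves of genus $0$ over $\Fpcl$. Sarashina \cite{Sar20} did the same for once punctured elliptic curves over $\Fpcl$ with $p$ odd. For hyperbolic curves of any genus over $\Fpcl$, Tamagawa \cite{Tam04}, extending work of Raynaud \cite{Ray02} and of Pop and Sa\"idi \cite{PS03}, showed that the tame fundamental group determines the curve up to finitely many possibilities. The use of Raynaud's theta divisor \cite{Ray82} to study fundamental groups comes from these three papers. Theorem \ref{thm:main3} allows every genus and every algebraically closed ground field of positive characteristic, and it describes all the isomorphisms.

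\begin{remark}
Wild ramification is essential to our method. We prove nothing about projective curves or about tame fundamental groups. Our local characters correspond to the part of order $p$ of (\ref{eq:DW}) for induced tori, which Artin--Schreier theory makes explicit, and we write all proofs in these explicit terms.
\end{remark}

The paper is arranged as follows. In \S\ref{sec:prel} we collect what we need about character sheaves of order $p$, their extensions to curves, inertia subgroups and theta divisors. The three theorems are proved in order in \S\ref{sec:pf1}, \S\ref{sec:pf2} and \S\ref{sec:pf3}. Appendix \ref{app:degen} describes some degenerations of Artin--Schreier covers, and Appendix \ref{app:count} contains a standard bound for torsion points.

\section{Preliminaries}\label{sec:prel}
\subsection{Notations and conventions}
All fields over which we do geometry have characteristic $p$, and $\wp(x)=x^p-x$. The letter $\ell$ denotes a prime different from $p$. Homomorphisms of profinite groups are continuous.

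Curves are smooth and connected unless we say otherwise. The Jacobian of a projective curve $C$ is denoted by $J_C$ and is written additively. A \emph{pointed curve} $(C,c)$ is a projective curve with a rational point. We write $K_c$ for the completion of its function field at $c$, $\Ocal_c$ for the ring of integers of $K_c$, and $A_c=\Gamma(C\setminus\{c\},\Ocal)$. An element of a discretely valued field is called \emph{reduced} if its normalized valuation is negative and prime to $p$. By Riemann--Roch, every element of $A_c$ is a difference of two reduced elements of $A_c$.

\subsection{Character sheaves of order $p$}\label{sec:CSp}
Let $K=k((t))$ with $k$ algebraically closed, and let $v$ be the valuation of $K^s$ with $v(t)=1$. All finite extensions of $K$ are taken inside $K^s$. For such an extension $E$, the normalized valuation is $v_E=[E:K]v$. We write $\delta(M/E)$ for the value of $v$ on the different of $M/E$.

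Fix a non-trivial character $\F_p\to\ql^\times$. For $T=\res_{E/K}\G_m$, the $p$-torsion subgroup of (\ref{eq:DW}) becomes
\begin{equation}
\CS_p(E):=\Hom(\pi_1(L^+T),\F_p)=\Hom(\gal_E,\F_p)=E/\wp E.
\end{equation}
The class of $z\in E$ is denoted by $[z]$. Serre's isomorphism respects the natural filtrations \cite{Ser61}, so the depth of a character sheaf is the Swan conductor of the corresponding character. We will use the following standard facts.
\begin{itemize}
\item[(D1)] The depth of $\chi\in\CS_p(E)$ is the least $n\geq0$ such that $\chi=[z]$ with $v_E(z)\geq-n$. If $z$ is reduced, then $[z]$ has depth $-v_E(z)$.
\item[(D2)] If $\chi\neq0$ has depth $n$, the extension cut out by $\chi$ has different exponent $(p-1)(n+1)$.
\end{itemize}

Let $K'=k'((t'))$ be a second such field and let $\alpha:\gal_K\to\gal_{K'}$ be an isomorphism. We define $E'$ by $\gal_{E'}=\alpha(\gal_E)$. We obtain isomorphisms $\alpha_*:\CS_p(E)\to\CS_p(E')$ which commute with restriction and with conjugation.

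\begin{definition}
We say that $\alpha$ is depth preserving if $\alpha_*$ preserves depths for every finite extension $E/K$.
\end{definition}

The upper numbering filtration of $\gal_K$ determines that of each open subgroup. Hence an isomorphism as in Theorem \ref{thm:main1} is depth preserving. If $\alpha$ is depth preserving, then
\begin{equation}\label{eq:different}
\delta(M/E)=\delta(M'/E')\quad\text{for all }K\subset E\subset M.
\end{equation}
Indeed, this is clear for tame extensions and follows from (D2) for cyclic extensions of degree $p$. It then follows for Galois extensions because their groups are solvable, and in general by transitivity of the different.

\subsection{The Lang isogeny and extension to curves}\label{sec:lang}
Let $(C,c)$ be a pointed curve over an algebraically closed field. We have $H^1(C,\Ocal)=K_c/(A_c+\Ocal_c)$, and we write $\bar z$ for the image of $z\in K_c$. The $p$-th power map induces the Frobenius $\Fr$ on this space. The Lang map $\wp=\Fr-1$ is an \'etale endomorphism of the vector group $H^1(C,\Ocal)$, so it is a finite \'etale isogeny.

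An \emph{extension} of $[z]\in\CS_p(K_c)$ is an element of $\Hom(\pi_1(C\setminus\{c\}),\F_p)=A_c/\wp A_c$ which restricts to $[z]$.

\begin{lemma}\label{lem:lang}
The extensions $\chi$ of $[z]$ are in bijection with the solutions $\xi\in H^1(C,\Ocal)$ of $\wp\xi=\bar z$, and $\xi$ depends additively on the pair $(z,\chi)$. In particular, extensions always exist.
\end{lemma}
\begin{proof}
If $h\in A_c$ represents $\chi$, then $z=h+\wp u$ with $u\in K_c$, and we put $\xi=\bar u$. This is well defined and additive. Conversely, if $\wp\bar u=\bar z$, then $z-\wp u\in A_c+\Ocal_c=A_c+\wp\Ocal_c$, which gives surjectivity. For injectivity we may take $z=0$ and $u=a+o$ with $a\in A_c$ and $o\in\Ocal_c$. Then $h+\wp a=-\wp o$ is regular on $C$, hence constant, and so $\chi=0$.
\end{proof}

This construction works in families. Suppose that $(C,c)$ is a family of pointed curves over an affine variety $\Spec R$, that $H^1(C,\Ocal)$ is free, that $t$ is a parameter along $c$, and that $z\in R((t))$. The equation $\wp\xi=\bar z$ defines an \'etale $R$-algebra $R_1$. Since $\wp$ is bijective on $tR_1[[t]]$, the proof above gives
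\begin{equation}\label{eq:family}
z=h+\wp u,\qquad h\in A_c\otimes_RR_1,\quad u\in R_1((t)).
\end{equation}
Suppose further that $z$ has a pole of order $n$ prime to $p$ with invertible leading coefficient. Then the covers $\wp w_0=h$ compactify to a smooth family of pointed curves over $R_1$. The punctured formal neighbourhood of its marked point is given by $\wp w=z$, where $w=w_0+u$. A parameter there is $t^aw^b$, where $pa-nb=1$.

\subsection{Inertia subgroups}\label{sec:inertia}
Let $U$ be an affine curve over an algebraically closed field $k$, with compactification $X$. Let $\Kcal$ be the function field of the universal cover of $U$, so that $\Pi:=\pi_1(U)=\gal(\Kcal/k(X))$. By a \emph{cover} we mean the projective curve $Y$ attached to a finite extension $k(Y)$ of $k(X)$ inside $\Kcal$. We write $\Pi_Y$ for the corresponding open subgroup and $Y_U$ for the inverse image of $U$.

A \emph{cusp} is a place of $\Kcal$ above a point of $X\setminus U$. Fix a cusp $\tilde x$ with inertia group $I\subset\Pi$, and let $K$ be the completion of $k(X)$ below it. We embed $\Kcal$ in $K^s$ by means of $\tilde x$. Every cover $Y$ then has a distinguished point $y$.

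\begin{lemma}\label{lem:inertia}
Distinct cusps have distinct non-trivial inertia groups, and the surjection $\gal_K\to I$ is an isomorphism.
\end{lemma}
\begin{proof}
A reduced function with a single pole $y_1\in Y\setminus Y_U$ defines a character of $\Pi_Y$ which is ramified at $y_1$ and nowhere else. Since two cusps have different images in some cover, this gives the first statement.

There is a cover with at least two points at infinity: take an Artin--Schreier cover of positive genus, followed by a non-trivial unramified cover. The abelian covers of its affine part realize every ramification index prime to $p$ at its distinguished point. So the kernel $N$ of $\gal_K\to I$ is a pro-$p$ group. By Lemma \ref{lem:lang}, its fixed field $\bigcup_YK_y$ has no Artin--Schreier extension. Hence $N=1$.
\end{proof}

We use primes to denote the same objects for a second affine curve $U'$ over $k'$. The only anabelian result that we will assume is the following one.

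\begin{theorem}[Tamagawa {\cite[\S1 and \S2]{Tam99}}]\label{thm:tam}
Suppose that $k$ and $k'$ are algebraically closed of positive characteristic and that $\alpha:\Pi\to\Pi'$ is an isomorphism. Then the characteristics agree, and $\alpha$ induces a bijection between the inertia groups of the cusps of $U$ and those of $U'$.
\end{theorem}

Given $\alpha$, we choose $\tilde x'$ to be the cusp with inertia group $\alpha(I)$, and we define $Y'$ by $\Pi'_{Y'}=\alpha(\Pi_Y)$. Dividing by the appropriate inertia groups, we get isomorphisms
\begin{equation}\label{eq:quot}
\pi_1(Y)\cong\pi_1(Y'),\qquad\pi_1(Y\setminus\{y\})\cong\pi_1(Y'\setminus\{y'\}).
\end{equation}
In particular $Y$ and $Y'$ have the same genus.

\begin{lemma}\label{lem:depth}
The restriction $\gal_K\to\gal_{K'}$ of $\alpha$ to $I$ is depth preserving.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:inertia}, every finite extension of $K$ is of the form $K_y$ for a cover $Y$. Let $\chi\in\CS_p(K_y)$ be non-zero, of depth $n$. An extension of $\chi$ defines a cover $Y_1\to Y$ of degree $p$ ramified only at $y$, and (D2) gives
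\[
2g(Y_1)-2=p(2g(Y)-2)+(p-1)(n+1).
\]
The same formula for $Y_1'\to Y'$ computes the depth of $\alpha_*\chi$, and the genera agree.
\end{proof}

\subsection{Theta divisors and ordinary characters}\label{sec:theta}
Let $C$ be a projective curve of genus $g\geq1$ over an algebraically closed field. Let $\Theta_C\subset J_C$ be the set of line bundles $L$ such that either $pL=0$, or the Fr\"obenius map
\begin{equation}\label{eq:frob}
H^1(C,L)\to H^1(C,L^{\otimes p})
\end{equation}
is not bijective. By Raynaud's theorem \cite[Th\'eor\`eme 4.1.1]{Ray82}, $\Theta_C$ is a proper closed subset of $J_C$ which contains the support of an ample divisor. (Raynaud works on the Frobenius twist of $J_C$, which does not affect these statements.)

\begin{definition}
A point $L\in J_C$ of finite order prime to $p$ is called ordinary if $p^iL\notin\Theta_C$ for all $i\geq0$.
\end{definition}

Such torsion points correspond to characters $\chi_L:\pi_1(C)\to\Fpcl^\times$ with finite image. Suppose that $L\neq0$ and that $\chi_L$ takes values in $\F_q$, where $q=p^r$. By the Artin--Schreier sequence, the dimension of $H^1(\pi_1(C),\F_q(\chi_L))$ is the stable rank of $\Fr^r$ on the space $H^1(C,L)$, which has dimension $g-1$. Therefore
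\begin{equation}\label{eq:ordinary}
L\text{ is ordinary}\iff\dim_{\F_q}H^1(\pi_1(C),\F_q(\chi_L))=g-1.
\end{equation}
Thus ordinarity is a group theoretic property.

Now let $\Ccal\to S$ be a family of semistable curves of compact type, so that $\Jcal=\Pic^0_{\Ccal/S}$ is an abelian scheme. Define $\Theta\subset\Jcal$ fibre by fibre by the same conditions. Away from $\Jcal[p]$, the two sides of (\ref{eq:frob}) form vector bundles of equal rank. Hence $\Theta$ is closed, and away from $\Jcal[p]$ it is locally the zero set of one function.

Consider a fibre whose components of positive genus are the $C_i$, and a point $L=(L_i)\in\prod J_{C_i}$ with $pL_i\neq0$ for all $i$. The kernel of the surjection $H^1(L)\to\bigoplus H^1(C_i,L_i)$ is the quotient of the sum of the fibres of $L$ at the nodes by the sections of $L$ on the rational components. Frobenius is bijective on this kernel. Hence
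\begin{equation}\label{eq:compact}
L\in\Theta\iff L_i\in\Theta_{C_i}\text{ for some }i.
\end{equation}

\section{Proofs of the Main Results}
\subsection{Proof of Theorem \ref{thm:main1}}\label{sec:pf1}
We begin with the following version of the theorem, which is the one needed later. The notation is that of \S\ref{sec:CSp}.

\begin{theorem}\label{thm:local}
Let $K=k((t))$ and $K'=k'((t'))$ with $k$ and $k'$ algebraically closed, and let $\alpha:\gal_K\to\gal_{K'}$ be a depth preserving isomorphism. Then there is a unique field isomorphism $\phi:K^s\to K'^s$ satisfying (\ref{eq:equiv}). It preserves valuations and maps $k$ onto $k'$.
\end{theorem}

We will first construct $\phi$ with values in a larger field. Fix a non-principal ultrafilter on the positive integers. For a finite extension $E/K$, let $\widetilde E$ be the ring of bounded sequences in $E'$, modulo the sequences which tend to $0$ along the ultrafilter. If $E'=k'((\varpi))$, then $\widetilde E=\tilde k((\varpi))$, where $\tilde k$ is the ultrapower of $k'$. Thus $\widetilde E=E'\otimes_{K'}\widetilde K$, and the extension $\widetilde M/\widetilde E$ has the same different as $M'/E'$. The union
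\[
\bK=\bigcup_E\widetilde E
\]
is a Galois extension of $\widetilde K$ with group $\gal_{K'}$, and it contains $K'^s$. The derivation $\partial=d/dt'$ is bounded on each $E'$ and extends termwise to $\widetilde E$. Its kernel there is the subfield $\widetilde E^p$, over which $\widetilde E$ has degree $p$.

We say that an additive map $T:K^s\to\bK$ has \emph{growth at most $r$} if two conditions hold. First, $T(\gamma x)=\alpha(\gamma)T(x)$ for all $\gamma$ in some open subgroup of $\gal_K$. Second, there is a constant $c$ such that
\[
v(Tx)\geq r\min(0,v(x))-c\quad\text{for all }x\in K^s.
\]

\begin{lemma}\label{lem:growth}
Let $T$ have growth at most $r\geq0$.
\begin{itemize}
\item[(i)] If $r<1$, then $T=0$.
\item[(ii)] If $T(1)=0$, then $T=T_1\circ\wp$, where $T_1$ has growth at most $r/p$.
\item[(iii)] If $r=1$ and $T(1)=0$, then $T=0$. If $r=1$ and $T(1)\neq0$, then $T/T(1)$ is a ring homomorphism.
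\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $x\in E$, where $E$ is so large that $T$ is $\gal_E$-equivariant. By (D2) there are Galois extensions $M/E$ for which $\delta=\delta(M/E)$ is arbitrarily large. The trace maps the inverse different onto the integers, so $x=\Tr_{M/E}(y)$ with $v(y)\geq v(x)-\delta$. By equivariance, $Ty\in\widetilde M$ and $Tx=\Tr_{\widetilde M/\widetilde E}(Ty)$. By (\ref{eq:different}), this last trace raises valuations by at least $\delta-1$. Hence
\[
v(Tx)\geq r\min(0,v(x)-\delta)-c+\delta-1,
\]
and the right hand side tends to infinity with $\delta$.

(ii) The map $\wp:K^s\to K^s$ is equivariant and surjective, with kernel $\F_p$. It satisfies $\min(0,v(\wp x))=p\min(0,v(x))$. The claim follows.

(iii) The first statement follows from (ii) and (i). For $a\in K^s$, the map $x\mapsto T(1)T(ax)-T(a)T(x)$ has growth at most $1$ and kills $1$. It is therefore zero, which gives the second statement.
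\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
In Steps 1 and 2 we extract an additive map from character sheaves of large depth. Step 3 turns it into a field embedding into $\bK$, and Step 4 shows that its image is $K'^s$.

\noindent\textbf{Step 1:} Let $x\in E$. We say that a bounded sequence $(x_n)$ in $E'$ \emph{represents} $x$ if
\[
\alpha_*[t^{-pn}x]=[t'^{-pn}x_n]\quad\text{for all }n.
\]
Since $\alpha$ is depth preserving, (D1) shows that there is such a sequence with $v(x_n)\geq v(x)$.

Two representing sequences differ by $t'^{pn}\wp(u_n)$, with $u_n\in E'$. As this difference is bounded, $v(u_n)\geq-n-c$ for some constant $c$. Therefore
\begin{equation}\label{eq:tendzero}
\partial\big(t'^{pn}\wp(u_n)\big)=-t'^{pn}\,\partial u_n\longrightarrow0.
\end{equation}
So the element $A(x)=(\partial x_n)_n\in\partial\widetilde E$ depends only on $x$. Since $\alpha_*$ is additive and commutes with restriction and conjugation, we obtain an additive map $A:K^s\to\bK$ which satisfies (\ref{eq:equiv}).

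\noindent\textbf{Step 2:} We claim that
\begin{equation}\label{eq:isometry}
v(A(x))=v(dx/dt)\quad\text{for all }x\in K^s.
\end{equation}
Suppose first that $x=y^p$ with $y\in E$. Then $[t^{-pn}x]=[t^{-n}y]$, so $x$ is represented by a sequence tending to $0$, and $A(x)=0$.

Suppose next that $v_E(x)$ is prime to $p$. For large $n$ the element $t^{-pn}x$ is reduced. So by (D1), a representing sequence with $v(x_n)\geq v(x)$ has $v(x_n)=v(x)$ for large $n$. Now
\[
v(dx/dt)=v(x)-[E:K]^{-1}-\delta(E/K),
\]
and there is the same formula for $v(\partial x_n)$. These agree by (\ref{eq:different}).

Every element of $E$ is either a $p$-th power, or a $p$-th power plus an element of the second kind. This proves (\ref{eq:isometry}).

\noindent\textbf{Step 3:} Put $\Phi(x)=A(x^pt)/A(t)$. This map is additive and satisfies (\ref{eq:equiv}). We have $\Phi(1)=1$ and $v(\Phi(x))=pv(x)$.

Fix $a\in K^s$ and let $T(x)=\Phi(ax)-\Phi(a)\Phi(x)$. Then $T(1)=0$ and
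\begin{equation}\label{eq:Tsmall}
v(Tx)\geq pv(x)+pv(a).
\end{equation}
By Lemma \ref{lem:growth}(ii), $T=T_1\circ\wp$ with $T_1$ of growth at most $1$. Suppose that $T_1\neq0$. Then $T_1$ is a non-zero multiple of a ring homomorphism $\psi$ of growth at most $1$. Applying the growth bound for $\psi$ to $1/\wp(t^n)$, we find that $v(T(t^n))\leq n+c$ for all $n\geq1$, with $c$ constant. This contradicts (\ref{eq:Tsmall}). Hence $T=0$, and $\Phi$ is a ring homomorphism.

Let $x\in E$ and $y=\Phi(x)$. For every $j\geq0$ we have $y^jA(t)=A(x^{pj}t)\in\partial\widetilde E$. If $y$ were not in $\widetilde E^p$, these elements would span $\widetilde E$ over $\widetilde E^p$. But $\partial\widetilde E$ is a subspace of dimension $p-1$. So $y\in\widetilde E^p$. We conclude that $\phi=\Phi^{1/p}$ is a field embedding $K^s\to\bK$ which preserves valuations and satisfies (\ref{eq:equiv}).

\noindent\textbf{Step 4:} Let $z\in K$ and $\alpha_*[z]=[z']$. Choose $w\in K^s$ and $w'\in K'^s$ with $\wp w=z$ and $\wp w'=z'$. Then $\phi(w)-w'$ is fixed by $\gal_{K'}$, so $\phi(z)-z'\in\wp\widetilde K$.

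Let $x\in K$ be represented by $(x_n)$, and let $\epsilon=t'/\phi(t)$, which is a unit. Taking $z=t^{-pn}x$, we get $\epsilon^{pn}\phi(x)-x_n\in t'^{pn}\wp\widetilde K$. As in (\ref{eq:tendzero}), it follows that
\[
\epsilon^{pn}\,\partial\phi(x)-\partial x_n\longrightarrow0\quad\text{in }\widetilde K.
\]
Apply this to $x=a^pt$, where $a\in K$, and to $x=t$, and take the ratio. Since $\partial\phi(t)$ is a unit, we see that $\phi(a)^p$ is a limit of elements of $K'$. Hence it lies in $K'$. It is killed by $\partial$, so $\phi(a)\in K'$. Thus $\phi(K)\subset K'$ and $\phi(K^s)\subset K'^s$.

Two valuation preserving embeddings satisfying (\ref{eq:equiv}) coincide, by Lemma \ref{lem:growth}(iii) applied to their difference. So the embedding attached to $\alpha^{-1}$ is inverse to $\phi$. Finally, any field isomorphism satisfying (\ref{eq:equiv}) maps $K$ onto $K'$. It therefore maps $k=\bigcap_nK^{p^n}$ onto $k'$, and it preserves valuations because a complete discrete valuation on a field is unique. This proves the uniqueness of $\phi$.
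\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $\breve K$ be the completion of the maximal unramified extension of $K$. Its absolute Galois group is the inertia group $\gal_K^0$. Theorem \ref{thm:local} gives a unique isomorphism $\phi:\breve K^s\to\breve K'^s$ which satisfies (\ref{eq:equiv}) for $\gamma\in\gal^0_K$.

The full group $\gal_K$ acts on $\breve K^s$, and the fixed field of an open subgroup $\gal_E$ is $E$. For $\gamma\in\gal_K$, the map $\alpha(\gamma)\phi\gamma^{-1}$ has the same property as $\phi$, so it equals $\phi$. Hence $\phi$ restricts to an isomorphism $K^s\to K'^s$ satisfying (\ref{eq:equiv}). Any such isomorphism preserves valuations, and so extends to $\breve K^s$. It is therefore unique.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}\label{sec:pf2}
We first attach some group theoretic invariants to a one-parameter family of character sheaves. Let $(C,c)$ be a pointed curve of genus at least $2$ over an algebraically closed field, let $J=J_C$, and let $z\in K_c$ be reduced. For $m$ prime to $p$, consider the triples
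\[
\bs=(s,\chi,\theta).
\]
Here $s\in\G_m$, the character $\chi$ is an extension of $[sz]$ with associated cover $\rho:C_\chi\to C$, and $\theta\in J_{C_\chi}[m]$. By \S\ref{sec:lang}, these triples are the points of a finite \'etale cover $S_m\to\G_m$, which carries a smooth family of curves $C_\chi$. The group $(\Z/m)^\times$ acts on $S_m$ by multiplying $\theta$. If $m_1$ divides $m$, then $S_{m_1}$ is a union of components of $S_m$. Define the closed subset
\[
D=\{(L,\bs)\in J\times S_m:\ \rho^*L+\theta\in\Theta_{C_\chi}\}.
\]

\begin{definition}
Let $\ell\nmid pm$. We let $N_{\ell,m}(s)$ be the number of pairs $(L,\bs)$, with $0\neq L\in J[\ell]$ and $\bs\in S_m$ above $s$, such that $\rho^*L+\theta$ is ordinary. The jump set $Z_{\ell,m}\subset\G_m$ is the set of $s$ at which $N_{\ell,m}$ does not take its maximal value.
\end{definition}

The point $\rho^*L+\theta$ is ordinary if and only if $(p^iL,p^i\bs)\notin D$ for all $i$. This is an open condition on $\bs$. Since $S_m\to\G_m$ is finite \'etale, we get the following description of the jump set.
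\begin{itemize}
\item[$(\dagger)$] We have $s\in Z_{\ell,m}$ if and only if there are $0\neq L\in J[\ell]$ and $\bs$ above $s$ such that $\rho^*L+\theta$ is not ordinary at $\bs$, but is ordinary at the generic point of the component of $S_m$ through $\bs$.
\end{itemize}

\begin{proposition}\label{prop:jump}
Suppose that $(C,c)$ and $z$ are defined over a field $F$, and form the above objects over $\overline F$.
\begin{itemize}
\item[(i)] For every $m$ there is an $n\geq1$ with the following property. If $\ell\nmid pm$ and $\sigma\in\Aut(\overline F/F)$ acts trivially on $J[\ell]$, then $\sigma^n$ acts trivially on $Z_{\ell,m}$.
\item[(ii)] Assume that $z\in A_c$. Then there are $m$ and $n$ with the following property. If $\ell$ is sufficiently large and $\sigma\in\Aut(\overline F/F)$ acts trivially on $Z_{\ell,m}$, then $\sigma^n$ acts trivially on $J[\ell]$.
\end{itemize}
\end{proposition}

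For part (ii) we need to know that the theta divisors really move with $s$. Assume that $z\in A_c$. We call a component $S$ of $S_m$ \emph{admissible} if $J\times jS\not\subset D$ for all $j\in(\Z/m)^\times$.

\begin{lemma}\label{lem:move}
Let $\Omega$ be an algebraically closed extension of the ground field, and let $W\subset J_\Omega$ be a closed irreducible subvariety of dimension one. Then for some $m$ there is an admissible component $S$ of $S_m$ such that $D\cap(W\times S_\Omega)$ contains an irreducible curve which dominates both factors.
\end{lemma}
\begin{proof}
The components of $S_m$, and their admissibility, are unaffected by extending the algebraically closed ground field. So we may work over $\Omega$.

By Lemma \ref{lem:degen}, the curves $\wp w=sz$ extend to a family of compact type $\Ccal\to\overline S$, with a map $\rho:\Ccal\to C$. Let $\Jcal$ be its Jacobian. We have the pull-back $\rho^*:J\times\overline S\to\Jcal$ and its dual $\rho_*$, and $\rho_*\rho^*=p$. Choose points of $\overline S$ above $s=0$ and $s=\infty$, and denote them by $0$ and $\infty$. Then
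\[
\Jcal_0=J^p\times\prod_EJ_E,\qquad\Jcal_\infty=J_{C_\infty}\times\prod_EJ_E.
\]
In each case $E$ runs over the components of positive genus of the fibre which are contracted by $\rho$. The curve $C_\infty$ is purely inseparable over $C$, so it has the same genus as $C$. Hence $\Theta_\infty:=\rho_*(\Theta_{C_\infty})$ is a proper closed subset of $J$.

Let $m\neq p$ be a prime. Replace $\overline S$ by a connected \'etale cover over which $\Jcal[m]$ is constant, and lift the points $0$ and $\infty$. For a section $\theta$ of $\Jcal[m]$, write $\theta_1,\dots,\theta_p\in J$ for the first $p$ coordinates of $\theta(0)$. The section $\rho_*\theta$ of $J[m]$ is constant, so
\begin{equation}\label{eq:norm}
\rho_*\theta(\infty)=\theta_1+\dots+\theta_p.
\end{equation}
We impose three conditions on $\theta$.
\begin{itemize}
\item[(a)] For each $i$, the curve $W+\theta_i$ is not contained in $\Theta_C$ and does not meet $J[p]$.
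\item[(b)] There is no $L\in W$ with $L+\theta_1\in\Theta_C$ and $pL+\theta_1+\dots+\theta_p\in\Theta_\infty$.
\item[(c)] For each $E$ in either of the two fibres and each $j\in(\Z/m)^\times$, we have $j\theta|_E\notin\Theta_E$.
\end{itemize}
Condition (a) excludes a proper closed subset of $\Jcal_0$, since $\dim J\geq2$. Condition (b) excludes a closed subset, since $W$ is complete. This subset is proper, because a general $\theta_1$ leaves only finitely many $L$, and we may then vary $\theta_2$. Neither subset depends on $m$. Condition (c) asks that $m-1$ multiples of $\theta$ avoid fixed proper closed subsets of $\Jcal_0$ and $\Jcal_\infty$.

Evaluation at $0$, or at $\infty$, identifies the sections with the $m$-torsion points of the fibre. By Lemma \ref{lem:count}, the proportion of sections which violate one of the conditions is $O(1/m)$. So for large $m$ we may choose $\theta$ satisfying all three. It defines a component $S$ of $S_m$. By (c) and (\ref{eq:compact}), we have $\rho^*L+j\theta(0)\notin\Theta$ for general $L\in J$. Hence $S$ is admissible.

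Let $D_W\subset W\times\overline S$ be the closed set where $\rho^*L+\theta\in\Theta$. Since $\Theta_C$ contains an ample divisor, there is an $L_0\in W$ with $L_0+\theta_1\in\Theta_C$. By (a), (c) and (\ref{eq:compact}), the point $(L_0,0)$ lies in $D_W$, the set $D_W$ is defined by one equation near this point, and $D_W\cap(W\times\{0\})$ is finite. Thus some irreducible curve in $D_W$ passes through $(L_0,0)$, and it dominates $\overline S$.

On the other hand, (b) and (\ref{eq:norm}) show that the restriction of $\rho^*L_0+\theta(\infty)$ to $C_\infty$ is not in $\Theta_{C_\infty}$. By (c) and (\ref{eq:compact}), $(L_0,\infty)\notin D_W$. So our curve is not $\{L_0\}\times\overline S$, and it dominates $W$ as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jump}]
(i) The number of isolated points in a fibre $D_L\subset S_m$ is bounded independently of $L\in J$. By $(\dagger)$, every point of $Z_{\ell,m}$ is the image of an isolated point of $D_L$ for some $L\in J[\ell]$. The curve $S_m$ and the set $D$ are defined over a finite extension of $F$, which is fixed by a bounded power of $\sigma$. This power fixes $L$, so it permutes the isolated points of $D_L$. A further bounded power fixes them all.

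(ii) Let $d=\dim J$, let $\Omega_1$ be an algebraic closure of $\overline F(J)$, and let $\eta\in J(\Omega_1)$ be the generic point. Let $\mathcal E\subset\Omega_1$ be the set of coordinates $s$ of those points $\bs$ which lie on an admissible component of some $S_m$ and satisfy $(\eta,\bs)\in D$.

We claim that $\overline F(\mathcal E)$ has transcendence degree $d$ over $\overline F$. Otherwise there is an algebraically closed field $\Omega$, with $\overline F(\mathcal E)\subset\Omega\subset\Omega_1$, over which $\Omega_1$ has transcendence degree one. Let $W$ be the Zariski closure of $\eta$ in $J_\Omega$. Lemma \ref{lem:move} then produces an element of $\mathcal E$ which is transcendental over $\Omega$. This is a contradiction.

Choose algebraically independent elements $s_1,\dots,s_d\in\mathcal E$. They come from admissible components $S^{(1)},\dots,S^{(d)}$, which we may regard as components of a single $S_m$. The Zariski closure of $(\eta,s_1,\dots,s_d)$ in $J\times\G_m^d$ has dimension $d$ and dominates both factors. It has a dense open subset $\Gamma$ with two properties. The fibres of $\Gamma\to\G_m^d$ are finite, and hence of bounded size. For each $(L,a_1,\dots,a_d)\in\Gamma$ and each $i$, there is a point $\bs\in S^{(i)}$ above $a_i$ with $(L,\bs)\in D$.

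By admissibility, there is a dense open subset $J^\circ$ of $J$, contained in the image of $\Gamma$, such that $\{L\}\times jS^{(i)}\not\subset D$ for all $L\in J^\circ$, all $i$ and all $j\in(\Z/m)^\times$. Call a non-zero $L\in J[\ell]$ good if all its non-zero multiples lie in $J^\circ$. By Lemma \ref{lem:count}, only $O(\ell^{2d-1})$ of the $\ell^{2d}$ points of $J[\ell]$ are not good.

Let $L$ be good, and choose $(L,a_1,\dots,a_d)\in\Gamma$. The point $\rho^*L+\theta$ is ordinary at the generic point of each $S^{(i)}$. So $(\dagger)$ shows that all the $a_i$ lie in $Z_{\ell,m}$, and they are fixed by $\sigma$. A bounded power of $\sigma$ fixes a field of definition of $\Gamma$, and then it permutes the fibre of $\Gamma$ above $(a_1,\dots,a_d)$. Hence there is an $n$, independent of $\ell$, $L$ and $\sigma$, with $\sigma^nL=L$. For large $\ell$, the subgroup fixed by $\sigma^n$ contains more than half of $J[\ell]$, so it is all of $J[\ell]$.
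\end{proof}

We now return to the setting of \S\ref{sec:inertia}. Lemma \ref{lem:depth} and Theorem \ref{thm:local} give an isomorphism $\phi:K^s\to K'^s$ which induces $\alpha$ on $I$. We use it to identify $k$ with $k'$. For every cover $Y$, it restricts to a continuous $k$-isomorphism $K_y\to K_{y'}$, and $\alpha_*[z]=[\phi(z)]$ for $z\in K_y$.

\begin{proposition}\label{prop:nil}
Let $Y$ be a cover, let $f'\in A_{y'}$, and put $z=\phi^{-1}(f')$. Then $\bar z\in H^1(Y,\Ocal)$ is killed by a power of $\Fr$.
\end{proposition}
\begin{proof}
By additivity we may assume that $f'$, and hence $z$, is reduced. We may also assume that $Y$ has positive genus. Step 1 constructs two families of curves, and Step 2 shows that their generic fibres have the same jump sets. Step 3 compares their reductions, and Step 4 concludes.

\noindent\textbf{Step 1:} Consider the algebraic group
\[
\widetilde B=\{(\lambda,\xi)\in\G_a\times H^1(Y,\Ocal):\ \wp\xi=\lambda\bar z\}.
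\]
It is finite and \'etale over $\G_a$, so its identity component $B$ is an affine curve. Let $B^\circ\subset B$ be the open set where $\lambda\neq0$. We have two smooth families of pointed curves of genus at least $2$ over $B^\circ$. For $b=(\lambda,\xi)$, let $C_b\to Y$ be the cover defined by the extension of $[\lambda z]$ attached to $\xi$, and let $C'_b\to Y'$ be the cover $\wp w'=\lambda f'$.

For $\lambda\in k$, transport the character of $\pi_1(Y'\setminus\{y'\})$ defined by $\lambda f'$ through (\ref{eq:quot}). The result is an extension of $[\lambda z]$. By Lemma \ref{lem:lang}, we obtain a homomorphism of abstract groups $k\to\widetilde B(k)$ which is a section of the projection. A subgroup of finite index of $k$ is mapped into $B(k)$. Hence there is an infinite set $B_1\subset B^\circ(k)$ such that, for $b\in B_1$, the covers $C_b$ and $C'_b$ correspond under $\alpha$.

\noindent\textbf{Step 2:} By \S\ref{sec:lang}, the punctured formal neighbourhoods of the marked points $c$ and $c'$ of the two families are given by $\wp w=\lambda z$ and $\wp w'=\lambda f'$. So $\phi:K_y\to K_{y'}$ extends to an isomorphism between them over $B^\circ$, by $w\mapsto w'$. For $b\in B_1$ we embed $k(C_b)$ in $\Kcal$, and we embed $k(C'_b)$ in $\Kcal'$ so that $w'=\phi(w)$. The specialization at $b$ of our isomorphism is then the restriction of $\phi$.

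Let $F=k(B)$, and let $C$ and $C'$ be the generic fibres of the two families. Choose a reduced function $f\in A_c$ on $C$, and let $z'\in K_{c'}$ be its image. After shrinking $B^\circ$, we may assume that $f$ and $z'$ extend over $B^\circ$ with invertible leading coefficients. Let $N_{\ell,m}(b,s)$ and $N'_{\ell,m}(b,s)$ be the counting functions of $(C_b,c,f_b)$ and $(C'_b,c',z'_b)$. They count points in the fibres of schemes which are \'etale and of finite type over $B^\circ\times\G_m$. So they are constructible functions.

Let $b\in B_1$ and $s\in k^\times$. By (\ref{eq:quot}), $\alpha$ matches the extensions of $[sf_b]$ with those of $[sz'_b]$. It identifies the fundamental groups of the corresponding projective curves, compatibly with their maps to $\pi_1(C_b)\cong\pi_1(C'_b)$. By (\ref{eq:ordinary}), we get
\[
N_{\ell,m}(b,s)=N'_{\ell,m}(b,s).
\]
The set where the two functions differ has constructible image in the curve $B^\circ$, and this image misses the infinite set $B_1$. So it misses the generic point. Thus, over $\overline F$, the jump sets of $(C,c,f)$ and $(C',c',z')$ satisfy
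\begin{equation}\label{eq:samejump}
Z_{\ell,m}=Z'_{\ell,m}\quad\text{for all $m$ prime to $p$ and all $\ell\nmid pm$.}
\end{equation}

\noindent\textbf{Step 3:} Suppose that $B$ contains a point $b_0=(0,\xi_0)$ with $\xi_0\neq0$. By Lemma \ref{lem:degen}, $J_{C'}$ has potentially good reduction at $b_0$. By (\ref{eq:family}), the curve $C$ is given by $\wp w_0=h$ with $h\in A_y\otimes\Ocal(B)$. The specialization of $h$ at $b_0$ defines a non-zero extension of the trivial local character, that is, a connected \'etale cover of $Y$. By Lemma \ref{lem:bad}, $J_C$ does not have potentially good reduction at $b_0$.

Fix a place of $\overline F$ above $b_0$, and a finite extension $F_1/F$ over which both Jacobians have semistable reduction at this place. Let $\sigma\in\Aut(\overline F/F_1)$ be an element of the inertia group which lifts a topological generator of its tame quotient. Then $\sigma$ acts trivially on $J_{C'}[\ell]$ for all $\ell$. On the other hand, the reduction of $J_C$ has a non-trivial toric part. Hence for any fixed $n\geq1$, the element $\sigma^n$ acts non-trivially on $J_C[\ell]$ for all large $\ell$ \cite[Exp.~IX]{SGA7}.

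Now take $m$ as in Proposition \ref{prop:jump}(ii) for $(C,c,f)$. By part (i) for $(C',c',z')$, a fixed power of $\sigma$ acts trivially on $Z'_{\ell,m}$ for all $\ell\nmid pm$. By (\ref{eq:samejump}) and part (ii), a fixed power of $\sigma$ acts trivially on $J_C[\ell]$ for all large $\ell$. This is a contradiction.

\noindent\textbf{Step 4:} We have shown that the \'etale isogeny $B\to\G_a$ has trivial kernel, so it is an isomorphism. Thus there is a polynomial $\xi(\lambda)=\sum_j\xi_j\lambda^j$, with coefficients in $H^1(Y,\Ocal)$, such that $\wp\xi(\lambda)=\lambda\bar z$. Comparing the coefficients of $\lambda^{p^i}$ gives $\xi_{p^i}=-\Fr^i\bar z$. This vanishes for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $\mathcal N_Y\subset K_y$ be the space of all $z$ such that $z^{p^n}\in A_y+\Ocal_y$ for some $n$. Proposition \ref{prop:nil} shows that $\phi^{-1}(A_{y'}+\Ocal_{y'})\subset\mathcal N_Y$, and hence $\phi^{-1}(\mathcal N_{Y'})\subset\mathcal N_Y$. By symmetry, $\phi(\mathcal N_Y)=\mathcal N_{Y'}$.

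Under the residue pairing between $K_y$ and its module of continuous differentials, the annihilator of $A_y+\Ocal_y$ is $H^0(Y,\Omega_Y^1)$. The Cartier operator is adjoint to $\Fr$, so the annihilator of $\mathcal N_Y$ is $\Oss(Y)$. Since $\phi$ preserves residues, the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main3}}\label{sec:pf3}
We will deduce the theorem from the following statement about universal covers.

\begin{theorem}\label{thm:global}
For every isomorphism $\alpha:\Pi\to\Pi'$ there is a unique field isomorphism $\phi:\Kcal\to\Kcal'$ such that $\phi\gamma=\alpha(\gamma)\phi$ for all $\gamma\in\Pi$. It restricts to an isomorphism $\Ocal(U)\to\Ocal(U')$.
\end{theorem}

We need two lemmas. For a projective curve $Y$, let $R_Y\subset k(Y)$ be the field generated over $k$ by the ratios of non-zero forms in $\Oss(Y)$. The proof of the first lemma uses the familiar device of adding a $p$-th power to a function in order to obtain an \'etale cover of $\A^1$, as in the positive characteristic version of Belyi's theorem.

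\begin{lemma}\label{lem:ratios}
Let $Y$ be a cover, and let $f\in\Ocal(Y_U)$ satisfy $df\neq0$. Then there are covers $Y_1$ and $Y_2$, of coprime degrees over $Y$, such that $f\in R_{Y_1}\cap R_{Y_2}$.
\end{lemma}
\begin{proof}
A general curve of genus $3$ is ordinary \cite{Kob75} and non-hyperelliptic. Let $Q$ be such a curve over $k$. Then $\Oss(Q)=H^0(Q,\Omega^1_Q)$ and $R_Q=k(Q)$.

Choose $x_0\in k(Q)$ with a simple pole at a point $P_0$. Let $\Sigma\not\ni P_0$ be a non-empty finite set which contains the other poles of $x_0$ and the zeros of $dx_0$. If the integers $n_P$ are large, there is a function $h$ with polar divisor $\sum_{P\in\Sigma}n_PP$. Then $x=x_0+h^p$ has degree $1+p\sum n_P$. Since $dx=dx_0$, the map $x:Q\to\PP^1$ is \'etale over $\A^1$. In this way we obtain every large degree congruent to $1$ modulo $p$. Choose two such maps whose degrees are coprime to each other and to $\deg f$.

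Let $Y_1$ and $Y_2$ be the normalized fibre products of these maps with $f:Y\to\PP^1$. They are connected, of coprime degrees over $Y$, and \'etale over $Y_U$. So we may regard them as covers. The maps $Y_i\to Q$ are separable, so pull-back embeds $\Oss(Q)$ in $\Oss(Y_i)$. Hence $f\in k(Q)\subset R_{Y_i}$.
\end{proof}

\begin{lemma}\label{lem:normalize}
An element $\tau\in\Pi$ which normalizes every open subgroup is trivial.
\end{lemma}
\begin{proof}
Let $Y$ be a Galois cover and put $A=\Ocal(Y_U)$. Then $\tau$ stabilizes every line in $A/\wp A=\Hom(\Pi_Y,\F_p)$, so it acts there by a scalar $e\in\F_p$. Let $f\in A$ and $h=\tau f-ef$. Applying the above to $af$, we see that $ah\in\wp A$ for all $a\in\Ocal(U)$.

If $h\neq0$, then some $ah$ has a pole, with polar part $\sum_ja_jt^{-j}$ say. For every $\lambda\in k$, the local class of $\lambda ah$ vanishes. This means that $\sum_i(\lambda a_{jp^i})^{1/p^i}=0$ for every $\lambda$ and every $j$ prime to $p$, which forces all the $a_j$ to vanish. So $h=0$. Taking $f=1$ gives $e=1$, and thus $\tau$ acts trivially on every Galois cover.
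\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $\phi:K^s\to K'^s$ be as in \S\ref{sec:pf2}. By Theorem \ref{thm:main2}, we have $\phi(R_Y)=R_{Y'}$ for every cover $Y$. For $f$, $Y_1$ and $Y_2$ as in Lemma \ref{lem:ratios}, it follows that
\[
\phi(f)\in k(Y_1')\cap k(Y_2')=k(Y'),
\]
since the degrees of $Y_1'$ and $Y_2'$ over $Y'$ are coprime. Such functions $f$ generate $k(Y)$. By symmetry we get $\phi(k(Y))=k(Y')$ for every cover $Y$.

Thus $\phi$ restricts to an isomorphism $\Kcal\to\Kcal'$, which induces an isomorphism $\alpha_1:\Pi\to\Pi'$. The automorphism $\beta=\alpha^{-1}\alpha_1$ stabilizes every open subgroup $H$ of $\Pi$. Hence
\[
\beta(\gamma)H\beta(\gamma)^{-1}=\beta(\gamma H\gamma^{-1})=\gamma H\gamma^{-1}\quad\text{for all }\gamma\in\Pi.
\]
Lemma \ref{lem:normalize}, applied to $\gamma^{-1}\beta(\gamma)$, gives $\beta=1$. So $\phi$ induces $\alpha$.

Now let $\phi_1:\Kcal\to\Kcal'$ be any isomorphism inducing $\alpha$. It maps $k(X)$ onto $k'(X')$, and $k=\bigcap_nk(X)^{p^n}$ onto $k'$. It maps $U$ to $U'$, since $U$ is the set of points of $X$ which are unramified in $\Kcal$. By Lemma \ref{lem:inertia}, it sends $\tilde x$ to $\tilde x'$, and it extends by continuity to an isomorphism $K^s\to K'^s$ which induces $\alpha$ on $I$. By the uniqueness in Theorem \ref{thm:local}, $\phi_1=\phi$.
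\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
An isomorphism of schemes $U\to U'$ lifts to the universal covers, uniquely up to the action of $\Pi'$. Changing the lift changes the induced isomorphism $\Pi\to\Pi'$ by the corresponding inner automorphism. The bijectivity now follows from Theorem \ref{thm:global}.
\end{proof}

\appendix
\section{Degenerations of Artin--Schreier covers}\label{app:degen}
We use the following standard facts. Let $C$ be a projective curve of positive genus over an algebraically closed field. Consider a Galois cover of $C$, of genus at least $2$, which is defined over the function field of a curve $S$. After a finite base change, its minimal regular model $\Ccal\to S$ is semistable, and the Galois group acts on it. The rational map $\Ccal\to C$ is a morphism, because $C$ is not rational. The components of a fibre $\Ccal_{s}$ which dominate $C$ correspond to the extensions of the valuation defined by the divisor $C\times\{s\}$ of $C\times S$. Finally, the Jacobian has potentially good reduction at $s$ if and only if $\Ccal_s$ is of compact type.

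\begin{lemma}\label{lem:degen}
Let $(C,c)$ be a pointed curve of positive genus, and let $z\in A_c$ be reduced. After a finite base change $\overline S\to\PP^1$, with $\overline S$ a projective curve, the curves $C_s:\wp w=sz$ extend to a family of compact type over $\overline S$ with a morphism to $C$. In a fibre above $s=0$, exactly $p$ components dominate $C$, and each maps isomorphically onto $C$. In a fibre above $s=\infty$, exactly one component dominates $C$, and it is purely inseparable over $C$.
\end{lemma}
\begin{proof}
We may assume that $s$ is a $p$-th power on $\overline S$. Above $s=0$ the function $sz$ has positive valuation, so the valuation splits completely. Above $s=\infty$ the residue class of $w/s^{1/p}$ is a $p$-th root of $z$. Since $z$ is not a $p$-th power, the valuation has a unique extension, and the residue field extension is purely inseparable. It remains to show that these fibres are of compact type.

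Let $r$ be the $p$-rank of $C$. By the Deuring--Shafarevich formula \cite{Sub75}, the generic fibre has $p$-rank $pr$. The $p$-rank of a semistable fibre is the sum of its toric rank and the $p$-ranks of its normalized components, and it cannot exceed the generic $p$-rank. Above $s=0$, the $p$ copies of $C$ already contribute $pr$. So the toric rank is zero.

For $s=\infty$, we write
\[
H^1(C_s,\ql)=H^1(C,\ql)\oplus\bigoplus_{\psi\neq1}H^1_c(C\setminus\{c\},\mathcal L_\psi(sz)),
\]
where $\psi$ runs over the characters of $\F_p$. The summand for $\psi$ is the stalk at $s$ of the Fourier transform of $z_*\ql$, where $z:C\setminus\{c\}\to\A^1$ is finite and separable. The local monodromy of $z_*\ql$ is finite at every point, and it is tame at infinity. Laumon's stationary phase formula \cite[2.3.3.1]{Lau87} therefore expresses the inertia representation of the Fourier transform at $\infty$ as a direct sum of twists, by characters, of local transforms $\mathcal F^{(0,\infty)}$ of semisimple representations. The functor $\mathcal F^{(0,\infty)}$ is an equivalence onto the category of representations with slopes less than $1$ \cite[2.4.3]{Lau87}. So inertia at $\infty$ acts semisimply on $H^1(C_s,\ql)$. Since the action is quasi-unipotent, it factors through a finite group. Hence the Jacobian has potentially good reduction.
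\end{proof}

\begin{lemma}\label{lem:bad}
Let $(Y,y)$ be a pointed curve over $k$, let $B$ be an affine curve over $k$, and let $h\in A_y\otimes\Ocal(B)$. Suppose that the geometric generic fibre of the family $\wp w=h$ is ramified at $y$, and that its specialization at $b_0\in B(k)$ defines a connected \'etale cover of $Y$. Then the Jacobian of the generic fibre does not have potentially good reduction at $b_0$.
\end{lemma}
\begin{proof}
The curve $Y$ has positive genus, and the generic fibre has genus at least $2$. Suppose that the fibre above $b_0$ of the semistable minimal regular model is of compact type, so that its components are smooth and its dual graph is a tree. Exactly one component $E$ dominates $Y$. It is the given \'etale cover, so $\Z/p$ acts freely on it.

The ramification point of the generic fibre specializes to a smooth point of the special fibre which is fixed by $\Z/p$. This point lies on a component $E'\neq E$, and $E'$ is stable under the group. The unique path from $E$ to $E'$ in the dual graph is then fixed. Its first edge is a fixed point on $E$, which is a contradiction.
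\end{proof}

\section{Torsion points on closed subsets}\label{app:count}
We include the proof of the following well known estimate.

\begin{lemma}\label{lem:count}
Let $Z$ be a proper closed subset of an abelian variety $A$ of dimension $d$ over an algebraically closed field. Then $|Z\cap A[\ell]|=O(\ell^{2d-2})$ as $\ell\to\infty$.
\end{lemma}
\begin{proof}
We may assume that $Z$ is irreducible, of dimension $e\leq d-1$. Let $H$ be a symmetric very ample divisor. The origin is the base locus of a linear subsystem of $|H|$. Pulling back by $\ell$, we see that $A[\ell]$ is the base locus of a subsystem of $|\ell^2H|$. As this base locus is finite, $e$ general members of the subsystem meet $Z$ in a finite set. This set contains $Z\cap A[\ell]$ and has at most $\ell^{2e}(H^e\cdot Z)$ points.
\end{proof}

\end{document}
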